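\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmnn}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\K{\mathbb K}
\def\bM{\mathbf M}\def\bL{\mathbf L}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\fo{\mathfrak o}\def\fc{\mathfrak c}\def\fg{\mathfrak g}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Framed Source Spaces and Cluster Complexes\\ of Arbitrary Lagrangian Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
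\maketitle

\begin{abstract}
Charest's theorem assigns an integral $A_\infty$-algebra, functorially, to a monotone $Pin_\pm$ lagrangian submanifold of minimal Maslov number at least two. We remove all three hypotheses. For every closed lagrangian $L$ in a closed symplectic manifold $M$, orientable or not, we construct a curved $A_\infty$-algebra on the Morse complex of $L$ with coefficients in a canonical local system, and we prove that it is functorial for hamiltonian isotopies. The ground ring is $\Z$ if $M$ is semipositive or if $H^{odd}(M;\Z)$ has no torsion. In general, only the order of that torsion is inverted.

The perturbations are single valued. Sphere bubbles are framed, so that no configuration has automorphisms, and the energy density of a map takes the place of interior markings.
\end{abstract}

\chapter*{Introduction}

\section*{Background}

Let $L$ be a closed lagrangian submanifold of a closed symplectic manifold $(M^{2n},\omega)$. Holomorphic disks with boundary on $L$ deform its Morse complex. Strings of disks joined by flow lines give the pearl complex of Oh and Biran--Cornea (\cite{BC}). Trees of disks, the clusters of Cornea and Lalonde (\cite{CL}), give the higher products. The main theorem of Charest (\cite{Ch}) assumes that $L$ is monotone and $Pin_\pm$, with minimal Maslov number $N_L\geq2$. It states that clusters then define an $A_\infty$-algebra with integer coefficients, whose bar complex is functorial for hamiltonian isotopies.

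For relatively spin, and in particular oriented, lagrangians, monotonicity is known to be unnecessary. With rational coefficients this is due to Fukaya, Oh, Ohta and Ono (\cite{FOOO}), and Charest and Woodward gave a cluster model for rational lagrangians (\cite{CW}). Integer coefficients were obtained in \cite{FOOOZ} when all nonconstant holomorphic spheres have positive Chern number. Rabah (\cite{R1}, \cite{R2}) has obtained them in every closed $M$, using global Kuranishi charts and the normally polynomial perturbations developed by Bai and Xu (\cite{BX}).

Less is known without a relative spin structure. The construction of \cite{FOOOZ} applies to every $L$ over $\F_2$, under the same positivity assumption. Zapolsky (\cite{Z}) defines integral pearl homology under a condition weaker than $Pin_\pm$, for monotone $L$. Kedar and Solomon (\cite{KS}) treat non-orientable relatively $Pin_\pm$ lagrangians over $\R$, under regularity assumptions on the moduli spaces. To our knowledge there has been no construction for arbitrary $L$ beyond the spherically positive case, even over $\F_2$ in a Calabi--Yau manifold.

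\section*{Strategy}

Denominators come from automorphisms of sphere bubbles. We regard a sphere with a marked point as a plane, and divide only by translations and \emph{positive} dilations. Configurations then have no automorphisms, but sphere bubbling occurs in codimension one. We treat it as clusters treat disk bubbling, by letting the node grow into a flow line, now in $M$. The source spaces are thus built from the real compactifications of \cite{KSV} and \cite{Ko}. The resulting structure is a curved form of the open-closed homotopy algebras of \cite{KaS}, defined over $\Z$ for every pair $(M,L)$.

The $A_\infty$ relations now fail by a term which comes from the spheres alone. A bulk deformation in the sense of \cite{FOOO} cancels it, provided that a Maurer--Cartan equation in the cochains of $M$ can be solved. The obstructions lie in $H^{odd}(M;\Z)$. We show that they are torsion by using the rotational symmetry of the planes, in the spirit of Floer (\cite{F}). Rotations of large prime order act freely, so no multivalued perturbation is needed. In the semipositive case we use instead the dimension count of Hofer and Salamon (\cite{HS}).

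For transversality, the perturbation depends on data read from the map, as in \cite{CM} and \cite{CW}. We use the energy density rather than the intersections with a divisor. This requires no rationality, and it leaves no divisors to compare in the proof of functoriality.

\section*{Overview}

\textbf{Source spaces and perturbations.} Chapter \ref{c1} defines framed clusters, their perturbations and their orientations. Everything is done in families over a simplex. The analytic statements are proved in chapter \ref{c4}, from the classical compactness and gluing theorems recalled there.

\textbf{Complexes.} The coefficients form a local system $\cR$ of graded rings on $L$, generated by oriented disks. It specializes to $\F_2$ coefficients for every $L$, and to the usual integer coefficients when $L$ is relatively spin. Some twisting is unavoidable: example \ref{rp2} shows that the constant coefficients of \cite{Ch} cannot always be kept when $N_L$ is odd.

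\textbf{Morphisms.} Let $h\mathcal L(M,\omega)$ be the groupoid whose objects are all closed lagrangian submanifolds $L$ together with regular auxiliary data $\cD$. Such data exist for every $L$ and every compatible almost complex structure. The morphisms are the homotopy classes of hamiltonian isotopies between the lagrangians.

\begin{thmnn}
Let $(M,\omega)$ be a closed symplectic manifold, and let $N$ be the order of the torsion subgroup of $H^{odd}(M;\Z)$. Put $R=\Z$ if $M$ is semipositive and $R=\Z[1/N]$ otherwise, and let $\Lambda$ be the Novikov ring over $R$ of section \ref{alg}.

For every closed lagrangian $L\subset M$, counting framed clusters deforms the Morse complex $C^*(L;\cR\otimes R)$ into a curved, gapped, filtered $A_\infty$-algebra $\cA(L,\cD)$ over $\Lambda$. The assignment $(L,\cD)\mapsto\cA(L,\cD)$ is a contravariant functor
\[
h\mathcal L(M,\omega)\longrightarrow hA_\infty(\Lambda)
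\]
to the homotopy category of such algebras.
\end{thmnn}

Thus $R=\Z$ when $M$ is monotone, Calabi--Yau, toric, or of dimension at most six. The algebra exists over $\F_2$ for every $L$ whenever $M$ is semipositive or $H^{odd}(M;\Z)$ has no $2$-torsion. Passing to bar complexes gives a functor to cochain complexes, which is the form of the statement in \cite{Ch}.

\textbf{What remains open.} One would like $R=\Z$ for every $M$. Theorem \ref{functor} reduces this to one equation that does not involve $L$. We solve it in chapter \ref{c5} over the ring $R$ above, but we have not solved it over $\Z$ when $N>1$ and $M$ is not semipositive. In that case our theorem does not contain Rabah's existence theorem for relatively spin lagrangians. The functor depends on a solution of this equation, chosen once for $M$. We do not discuss strict units, or comparisons with the virtual constructions.

\chapter{Moduli of framed clusters}\label{c1}

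\section{Geometric setting}\label{setting}

Let $P$ be a simplex of dimension at most three, with barycentric coordinates $t_i$. Let $(L_t)_{t\in P}$ be a smooth family of closed lagrangians in which every path is a hamiltonian isotopy. Put $\bM=P\times M$ and $\bL=\bigcup_t\{t\}\times L_t$. Area and Maslov index are homomorphisms $\omega$ and $\mu$ on $H_2(\bM,\bL)$. We allow $\bL=\emptyset$, and then call the data \emph{closed}.

The vector field $\dot t_i=t_i(t_i-\sum_jt_j^2)$ on $P$ is tangent to the faces. Its zeros are their barycenters, they are hyperbolic, and their unstable manifolds are the open faces. We choose:
\begin{itemize}
\item a smooth family $J_t$ of $\omega$-compatible almost complex structures;
\item a smooth function $\hbar:P\to(0,\infty)$ such that every nonconstant $J_t$-holomorphic sphere, or disk with boundary on $L_t$, has area greater than $\hbar(t)$;
\item on each of $\bM$ and $\bL$, a Morse--Smale lift $X$ of the above field, which over each barycenter is the negative gradient of a Morse function.
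\end{itemize}
Such choices over $\partial P$ extend over $P$. For $\hbar$, this is because the least area is positive and lower semicontinuous in $t$.

For a zero $y$ of $X$, let $W_y$ be its unstable manifold and $|y|=\dim W_y$. The zeros generate the Morse complex of the family (see \cite{Hu}). Filtering by the dimension of the faces shows that this complex computes the cohomology of the total space, with any local coefficients. Projection to the zeros lying over a union of faces computes the restriction map.

\section{Framed clusters}

Let $G=\{z\mapsto az+c\mid a>0,\ c\in\C\}$, and let $\mathbb H$ be the closed upper half-plane. We write $\cE(u)=\frac12\int|du|^2$ for the energy in the metric given by $J_t$.

\begin{defi}
A \emph{(framed) cluster} $C$ consists of the following.
\begin{enumerate}
\item A finite rooted tree whose edges are coloured \emph{open} or \emph{closed}. The root edge is $(-\infty,0]$, each leaf is $[0,\infty)$, and each interior edge $e$ is a segment $[0,\lambda_e]$. The coordinate increases upwards, that is, away from the root. An edge of length zero is a \emph{node}. A vertex need not have incoming edges. The tree $\R$ with no vertex is a \emph{line}.
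\item For each vertex $v$, the surface $\Sigma_v=\mathbb H$ if its outgoing edge is open, and $\Sigma_v=\C$ if it is closed. The outgoing edge is attached at $\infty$. The incoming edges are attached at distinct \emph{special points}: $\ell_v$ open edges on the boundary and $r_v$ closed edges in the interior.
\item Points $t_v\in P$, smooth disks or spheres $u_v:\Sigma_v\cup\{\infty\}\to M$ with boundary on $L_{t_v}$, and smooth paths $\gamma_e$, in $\bL$ for open edges and in $\bM$ for closed edges. The paths agree with $(t_v,u_v)$ at the attaching points.
\end{enumerate}
Each vertex must be of one of two kinds. At a \emph{ghost}, $u_v$ is constant, and $\ell_v+2r_v\geq2$ if $\Sigma_v=\mathbb H$, while $r_v\geq2$ if $\Sigma_v=\C$. At a \emph{live} vertex, $\cE(u_v)>\hbar(t_v)$ and $\omega(u_v)>\hbar(t_v)/2$.

Isomorphisms act on each $\Sigma_v$ by an element of $G$. The open leaves are ordered from left to right. The closed leaves are not ordered.
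\end{defi}

A cluster is called open or closed according to its root. Its \emph{type} consists of this colour, its area $\omega(C)$, and its numbers $\ell$ and $r$ of open and closed leaves. Its \emph{size} is
\[
|C|=\frac{8\,\omega(C)}{\min\hbar}+2\ell+3r-\begin{cases}2&C\text{ open},\\3&C\text{ closed}.\end{cases}
\]
The size is the sum of the sizes of the vertices, and each vertex has size at least $1$.

We write $C_i\to C$ for Gromov convergence with all rescalings in $G$, together with convergence of the $t_v$, of the lengths, and of the paths on compact sets. Each vertex $w$ of $C$ thus comes with vertices $v_i$ of $C_i$ and maps $\psi_{w,i}\in G$ such that $u_{v_i}\circ\psi_{w,i}\to u_w$ smoothly away from the special points and $\infty$, and no energy is lost. Ordinary Gromov convergence gives such a limit along a subsequence. Indeed, its rescalings fix $\infty$, so they are affine, and their rotation angles subconverge. If edges break at zeros of $X$, the limit is a \emph{broken} cluster, and its unbroken parts are its \emph{pieces}.

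\section{Views}

The \emph{mass} $\sigma$ of a cluster is the measure on $\bigsqcup_v\Sigma_v$ with density $|du_v|^2/2\hbar(t_v)$, plus a unit atom at the foot of each leaf. We count this atom as lying above its leaf. The mass above any edge is then at least $1$.

A \emph{frame} is a pair $\alpha=(v,\phi)$ with $\phi(z)=az+c$ in $G$. Its \emph{height} $h_\alpha$ is $\operatorname{Im}c/a$ if $\Sigma_v=\mathbb H$, and $\infty$ otherwise. A \emph{flag} is a pair $\alpha=(v,e)$ with $e$ incident to $v$. Its height is the length of $e$.

Let $\overline\C=\C\cup S^1$ be the radial compactification, on which $G$ acts smoothly. We define a map $\pi_\alpha:\bigsqcup_w\Sigma_w\to\overline\C$, almost everywhere for $\sigma$.
\begin{itemize}
\item For a frame, $\pi_\alpha$ is $\phi^{-1}$ on $\Sigma_v$, and sends everything above a special point $z$ of $v$ to $\phi^{-1}(z)$. For a flag, it sends everything above $e$ to $0$.
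\item Any other point $\zeta$ separates from $\alpha$ at a vertex $w$ below $\alpha$. Let $z_\zeta,z_\alpha\in\Sigma_w$ be the points on or above which they lie. Then $\pi_\alpha(\zeta)=(z_\zeta-z_\alpha)/|z_\zeta-z_\alpha|\in S^1$.
\end{itemize}
The \emph{view} from $\alpha$ is the measure $\sigma_\alpha=(\pi_\alpha,u)_*\sigma$ on $\overline\C\times M$.

\begin{lem}\label{views}
\begin{enumerate}
\item In a cluster, distinct frames on live vertices have distinct views, and so do distinct edges of the same colour. In particular, a cluster with a vertex has no nontrivial automorphism.
\item Let $C_i\to C$. Suppose that the flags $\alpha_i$ correspond to a flag $\alpha$, or that $\alpha_i=(v_i,\phi_i)$ and $\alpha=(w,\phi)$ with $\psi_{w,i}^{-1}\phi_i\to\phi$. Then $\sigma_{\alpha_i}\to\sigma_\alpha$ weakly.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A nontrivial translation or dilation preserves no nonzero finite measure without atoms on $\C$. This separates the frames on one live vertex.

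Over $S^1$, a frame has the same view as the outgoing edge of its vertex. So we compare two edges $e$ and $e'$. Suppose that $e'$ is above $e$. In the cases considered, some vertex between them is live or has a second incoming edge, since a ghost with a single incoming edge changes the colour. Hence $e'$ sees more mass on $S^1$ than $e$ does.

If neither is above the other, they lie above distinct special points $z$ and $z'$ of one vertex. Let $H\subset S^1$ be the set of directions having negative inner product with $z'-z$. The definition gives $\pi_e^{-1}(H)\subset\pi_{e'}^{-1}(H)$, and the difference contains the mass above $e$. So the views differ.

An automorphism therefore fixes every edge and every frame on a live vertex. On a ghost it fixes the special points, so it is the identity there as well.

(2) The maps $\psi_{w,i}$ do not rotate. For each vertex $w'$ of $C$, the maps $\pi_{\alpha_i}\circ\psi_{w',i}$ therefore converge to $\pi_\alpha$, locally uniformly away from the special points. The same holds at the atoms, and no mass is lost.
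\end{proof}

\section{Coherent systems of perturbations}

A \emph{moment} of a measure on $\overline\C\times M$ is the integral of a smooth function. A \emph{test} is a function $\chi$ of a positive measure, with values in $[0,1]$, which is a smooth compactly supported function of finitely many moments, one of them the total mass. We write $\supp\chi$ for the set of measures whose moments lie in that compact support. It is weakly compact.

\begin{defi}\label{pattern}
A \emph{pattern} consists of a test $\chi$, a compact set $K$, and a smooth function $\eta$ of the height, with values in $[0,1]$ and equal to $1$ near $\infty$. There are two kinds.

In a \emph{flag pattern}, $K\subset(0,\infty)$ and $\supp\eta\subset(\max K,\infty]$. The pattern also specifies a colour and an end, upper or lower, of an edge. Its \emph{sites} are the flags of that colour and end with $\sigma_\alpha\in\supp\chi$ and $h_\alpha\in\supp\eta$.

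In a \emph{frame pattern}, $K\subset\C$ and $\supp\eta\subset(-\min_K\operatorname{Im},\infty]$. The pattern also specifies $\delta>0$ and an affine function $F$ of finitely many moments, with values in $\R^3$. For every $\varsigma\in\supp\chi$ we require:
\begin{enumerate}
\item[(i)] $\varsigma(K\times M)>1$;
\item[(ii)] $\varsigma(B_\delta(z)\times M)\leq\frac12$ for all $z\in K$;
\item[(iii)] the map $G\to\R^3$, $g\mapsto F(g_*\varsigma)$, has invertible derivative at the identity.
\end{enumerate}
Its \emph{sites} are the frames with $F(\sigma_\alpha)=0$, $\sigma_\alpha\in\supp\chi$ and $h_\alpha\in\supp\eta$.

The \emph{weight} of a site is $w_\alpha=\chi(\sigma_\alpha)\eta(h_\alpha)$.
\end{defi}

For a site $(v,\phi)$, the set $\phi(K)$ lies in the interior of $\Sigma_v$. It contains no special point by (ii), so $v$ is live by (i).

\begin{lem}\label{sites}
\begin{enumerate}
\item The number of sites in a cluster is bounded in terms of the pattern alone.
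\item If $C_i\to C$, every sequence of sites subconverges to a site of $C$. Every frame site of $C$ is the limit of frames of $C_i$ with $F=0$, which are unique for large $i$.
\item Let $\alpha$ be a flag of positive height, or a frame on a live vertex, of $C$. Let $K_0$ be a compact subset of the interior of that edge or vertex, without special points. Let $C'$ be any other cluster. There is a pattern whose only site in $C$ is $\alpha$, with weight $1$ and with $K$ covering $K_0$, and whose sites in $C'$ all have the view $\sigma_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The test bounds the total mass. This bounds the number of leaves and live vertices, hence of edges, and settles the case of flags.

For frames, (iii) and the compactness of $\supp\chi$ show that the sites on one vertex are uniformly separated in a left invariant metric on $G$. Associate with a site $(v,\phi)$ the set of pairs $\zeta,\zeta'\in\phi(K)$ with $|\zeta-\zeta'|\geq a\delta$. By (i) and (ii), this set has measure at least $\frac12$ for $\sigma\times\sigma$. A given pair confines $\phi$ to a left translate of a fixed compact subset of $G$, so it serves a bounded number of sites. The total measure of $\sigma\times\sigma$ is bounded, and (1) follows.

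(2) This is clear for flags. Suppose that $(v_i,\phi_i)$ are sites and that $\psi_{w,i}^{-1}\phi_i$ diverges for every vertex $w$ into which $v_i$ degenerates. Along a subsequence, the mass of each vertex or leaf of $C$ then either escapes to $S^1$ or concentrates at a point of $\C$, in the coordinate $\phi_i$. Two distinct such points would make $\psi_{w,i}^{-1}\phi_i$ converge, where $w$ is the vertex at which the two masses separate. So the limiting view lies over at most one point of $\C$, which contradicts (i) and (ii). The sites thus subconverge to a frame, and this frame is a site by lemma \ref{views}.

For the second statement, take any frames $\alpha_i$ converging to the site. The maps $g\mapsto F(g_*\sigma_{\alpha_i})$ converge with all derivatives, and the inverse function theorem applies by (iii).

(3) Let $\alpha$ be a frame. Its view has trivial stabilizer in $G$, so its three derivatives along $G$ are linearly independent distributions. Three moments therefore give an $F$ which vanishes at $\sigma_\alpha$ and satisfies (iii) there. Since the vertex is live, we can take $K$ large enough, without special points, and then $\delta$ small enough, that (i) and (ii) hold with room to spare. All three conditions now follow from finitely many strict inequalities between moments. Choose $\chi$ supported where these hold, and $\eta$, so that $w_\alpha=1$. For a flag there is no condition to arrange.

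By (1), the pattern has finitely many sites in $C$ and $C'$. By adding moments and shrinking $\chi$, we remove those whose view is not $\sigma_\alpha$. Lemma \ref{views} finishes the proof.
\end{proof}

A \emph{subcluster} $S$ of $C$ is a connected set of vertices, with all the incident edges. The edges leading out of $S$ are its root and leaves. Its type, mass and views are those of $S$ alone, while its flags keep their heights from $C$. Fix a smooth function $\kappa:[0,\infty]\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$.

\begin{defi}
A \emph{shape} consists of a type, a number $\lambda_0\geq1$, and patterns $\Pi_0,\dots,\Pi_j$ with $j\geq0$. A \emph{term} is a shape together with a smooth family $Y$ of vector fields, supported over the set $K$ of $\Pi_0$:
\begin{itemize}
\item If $\Pi_0$ is a frame pattern, $Y(z,t)$ is a vector field on $M$, for $z\in\C$ and $t\in P$. For a site $\alpha=(v,\phi)$, put $Y^\alpha(z)=a^{-1}Y(\phi^{-1}z,t_v)$ on $\Sigma_v$.
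\item If $\Pi_0$ is a flag pattern, $Y(s)$ is a vector field on $\bL$ or $\bM$, tangent to the faces. For a site $\alpha=(v,e)$, let $Y^\alpha$ be $Y(s)$ at distance $s$ from $v$ along $e$.
\end{itemize}
The value of the term on $C$ is
\[
\sum_Sc(S)\sum_{\alpha\in\Pi_0(S)}w_\alpha Y^\alpha,\qquad
c(S)=\prod_{e\text{ interior}}\kappa\Big(\frac{\lambda_e}{\lambda_0}\Big)\prod_{e\text{ exterior}}(1-\kappa(\lambda_e))\prod_{i=1}^{j}\ \sum_{\alpha\in\Pi_i(S)}w_\alpha .
\]
Here $S$ runs over the subclusters of the given type, $e$ over the edges of $S$, and $\Pi_i(S)$ is the set of sites of $\Pi_i$ in $S$.
\end{defi}

The patterns $\Pi_1,\dots,\Pi_j$ are needed only in lemma \ref{equiv}. Coherence is built into the formula. Subclusters cut at a short edge do not contribute. Neither do subclusters containing a very long edge, and such an edge behaves like a root or leaf on each side. By lemmas \ref{views} and \ref{sites}, the value of a term is therefore continuous under convergence, and tends to its values on the pieces of a broken limit.

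A subcluster with a site has a bounded number of edges. So boundedly many such subclusters contain a given vertex $v$. The $L^2$ norm of $Y^\alpha$ does not depend on the scale $a$. Hence the value of the term along $u_v$ has $L^2$ norm at most $c\sup|Y(\cdot,t_v)|$, where the constant $c$ depends only on the shape. Fix such a constant for each shape. The \emph{norm} of the term is $c\sup(\hbar^{-1/2}|Y|)$, and is zero if $\Pi_0$ is a flag pattern.

\begin{defi}\label{system}
A \emph{coherent system of perturbations} $\nu$ is a sum of terms of distinct shapes, such that:
\begin{enumerate}
\item only finitely many have area and number of leaves below any given bound;
\item over each face of dimension $p$, the sum of their norms is less than $10^{p-3}$.
\end{enumerate}
A \emph{datum} is a tuple $\cD=(J,\hbar,X,\nu)$. A \emph{trajectory} is a cluster, other than a constant line, which satisfies
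\begin{equation}\label{floer}
\partial_1u_v+J_{t_v}\partial_2u_v=\nu(C)(u_v),\qquad\dot\gamma_e=(X+\nu(C))(\gamma_e).
\end{equation}
\end{defi}

A datum over $\partial P$ extends over $P$. There are at most four facets, and each $Y$ extends with at most twice its norm, so (2) persists.

For a trajectory, (2) and the energy identity give
\begin{equation}\label{energy}
\cE(u_v)=\omega(u_v)+\tfrac12\|\nu(C)(u_v)\|_{L^2}^2<\omega(u_v)+\tfrac12\hbar(t_v).
\end{equation}
The total energy is thus at most $2\omega(C)$, and it bounds the integral of any $2$-form. Trajectories of bounded area therefore represent finitely many homology classes modulo torsion, independently of $\nu$. In particular, their areas generate a discrete monoid.

\section{Operators and orientations}\label{ori}

The root and the leaves of a trajectory converge to zeros $y_0$ and $y_1,y_2,\dots$ of $X$. The trajectory lies over the open face that contains $y_0$, since all the vector fields are tangent to the faces. Put $\K=\R$ for open objects and $\K=\C$ for closed ones, and let $\|y\|=|y|-\dim_\R\K$. Define
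\[
\ind C=\|y_0\|-\sum_{i\geq1}\|y_i\|+\mu(C)-1,\qquad\dim C=\ind C-\#\{\text{nodes}\}.
\]
The index of a broken trajectory is the sum of the indices of its pieces plus the number of breakings.

The \emph{stratum} of $C$ consists of the clusters over the same open face with the same tree, nodes and limits $y_i$. We call $C$ \emph{regular} if the linearization of \eqref{floer} along its stratum is onto. This operator is the classical one plus an operator of finite rank (section \ref{trans}). A datum is \emph{regular} if all its trajectories with $\dim C\leq0$ are regular.

For a virtual vector space $V$, let $\fo(V)\cong\Z$ be its orientation line, placed in degree $\dim V$. We use the Koszul sign rule throughout. Put $\fo_y=\fo(T_yW_y-\K)$. For a disk or sphere $u$, let $I(u)$ be the index of the Cauchy--Riemann operator on sections vanishing at $\infty$, and let $\fo_u=\fo(I(u))$. Its degree is $\mu(u)$.

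Let $C$ have no nodes. First freeze the special points, the lengths and $\nu(C)$, and do not divide by reparametrizations. Solving from the root upwards identifies the index of the linearized problem with
\[
I_C=TW_{y_0}-\sum_{i\geq1}TW_{y_i}+\sum_vI(u_v).
\]
This identification is compatible with linear gluing, at nodes and at breakings.

The reparametrizations of $v$ have Lie algebra $\fg_v=\K\oplus\R\xi_v$, where $\xi_v$ shrinks the configuration on $\Sigma_v$. The virtual tangent space $T_C$ of the space of trajectories satisfies
\[
T_C+\sum_v\fg_v=I_C+\sum_{e\neq\text{root}}\K_e+\sum_{e\text{ interior}}\R\,\partial_{\lambda_e},
\]
where $\K_e$ moves the special point of $e$. For an interior edge $e$ with upper vertex $v$, identify $\fg_v$ with $\K_e\oplus\R\partial_{\lambda_e}$, sending $\xi_v$ to $\partial_{\lambda_e}$. Contract the corresponding orientation lines by composition, that is, by the graded trace. This is the same as cancelling the two summands by $-\mathrm{id}$. We obtain
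\begin{equation}\label{iso}
\fo(\R\xi)\otimes\fo(T_C)\otimes\bigotimes_{i\geq1}\fo_{y_i}\ \xrightarrow{\ \cong\ }\ \fo_{y_0}\otimes\bigotimes_v\fo_{u_v},
\end{equation}
where $\xi$ belongs to the lowest vertex. For a line we take $\xi=-\dot\gamma$, the upward translation. Comparing degrees gives $\dim T_C=\ind C$.

A node at $z_0$ is smoothed by identifying the coordinates on its two sides through $z=z_0+\rho z'$, with $\rho>0$. We extend the length of the node to this side by $\lambda=-\rho$.

\begin{lem}\label{signs}
Identify determinant lines by linear gluing.
\begin{enumerate}
\item At a trajectory with one node, \eqref{iso} is continuous across $\lambda=0$.
\item Near a broken trajectory with lower piece $C'$ and upper piece $C''$, both of index zero, \eqref{iso} is the composite of the isomorphisms for $C'$ and $C''$. Here $\xi'\wedge\xi''$ corresponds to $\xi\wedge\mathbf n$, where $\mathbf n\in T_C$ points towards the breaking.
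\end{enumerate}
\end{lem}

\begin{proof}
(1) On the smoothed side, keep $z_0$ and $\lambda$ as redundant variables and divide by the reparametrizations of $z'$. This description agrees with the one for $\lambda\geq0$. Translating or shrinking the configuration in the coordinate $z'$ is compensated by the opposite change of $z_0$ or $\lambda$. Eliminating the redundant variables therefore cancels $\fg_v$ against $\K_e\oplus\R\partial_\lambda$ by $-\mathrm{id}$, up to positive factors. This is the convention chosen above.

(2) We have $I_C=I_{C'}+I_{C''}$, and the factor $\fo_y$ at the breaking is contracted. If both pieces have vertices, then $\xi=\xi'$, and the contraction puts $\mathbf n=\partial_\lambda$ in the place of $\xi''$. If only $C''$ is a line, then $(\xi,\mathbf n)=(\xi',\xi'')$. If only $C'$ is a line, then $(\xi,\mathbf n)=(\xi'',-\xi')$. If both are lines, then $(\xi,\mathbf n)=(\xi'+\xi'',\xi''-\xi')$. Each pair is oriented like $(\xi',\xi'')$.
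\end{proof}

\chapter{The framed cluster complex}

\section{Algebraic setting}\label{alg}

In this chapter and the next, $R$ is any commutative ring. We grade the group ring $\Z[H_2(M)]$ by $|e^\beta|=2c_1(\beta)$. The following coefficients are a variant of the canonical orientations of \cite{Ch} and \cite{Z}.

\begin{defi}
For $y\in\bL$, let $\cR_y$ be the $\Z[H_2(M)]$-module generated by the pairs $(u,o)$. Here $u$ is a disk in $(\bM,\bL)$ with $u(\infty)=y$, and $o$ is a generator of $\fo_u$, formed with the vertical tangent bundles. The degree of $(u,o)$ is $\mu(u)$. The relations are homotopy, $(u,-o)=-(u,o)$, and
\[
(u\#w,\ o\#o_w)=e^{[w]}(u,o)
\]
for a sphere $w$, with its complex orientation $o_w$, attached at an interior point.
\end{defi}

Attaching two disks to a constant disk makes $\cR$ a local system of graded unital rings.

For a graded group $V$, let $V\{T\}$ be the graded group of series $\sum_{E\geq0}v_ET^E$ with finitely many exponents below any bound, where $|T|=0$. Put $\Gamma=R[H_2(M)]$, $\Lambda=\Gamma\{T\}$ and
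\[
\cA=\Big(\bigoplus_{y\in\bL}\fo_y\otimes\cR_y\otimes R\Big)\{T\},\qquad
\cB=\Big(\bigoplus_{y\in\bM}\fo_y\otimes\Gamma\Big)\{T\}.
\]
The sums are over the zeros of $X$. These are Morse complexes, with degrees shifted by one and by two respectively.

\section{Definition of the operations}

Fix a regular datum. A trajectory $C$ without nodes and an orientation $o$ of $T_C$ give a multilinear map $m_{C,o}$, with one input for each leaf. To define it, apply \eqref{iso} to $\xi$, $o$ and the factors $\fo_{y_i}$ of the inputs, and multiply by $T^{\omega(C)}$. If $C$ is open, glue its vertices and the disks carried by the open inputs along the edges. This gives an oriented disk at $y_0$, hence an element of $\cR_{y_0}$. If $C$ is closed, use the complex orientations of its vertices and multiply by $e^{[C]}$.

If $\ind C=0$, then $T_C=0$ is canonically oriented, and we obtain a map $m_C$ of degree one. Let $b\in\cB$ have degree zero and only positive exponents. Since $b$ is even, it can be inserted at all the closed leaves without ordering them. Define
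\[
m_\ell(x_1,\dots,x_\ell)=\sum_{C\text{ open}}m_C(x_1,\dots,x_\ell;b,\dots,b),\qquad
\fc(b)=\sum_{C\text{ closed}}m_C(b,\dots,b).
\]
The sums run over isomorphism classes of trajectories of index zero, so they involve no division. Below any given power of $T$, the size of $C$ is bounded, and the sums are finite by proposition \ref{regular}. We write $m_\ell'(x_1,\dots,x_\ell;c)$ and $\fc'(c)$ for the sums in which one copy of $b$ is replaced by $c$, in all possible ways.

\begin{thm}\label{relations}
For every $(M,\bL)$, every $R$ and every such $b$, we have $\fc'(\fc(b))=0$ and
\[
\sum_{i,j}(-1)^{\|x_1\|+\dots+\|x_i\|}\,m_{\ell-j+1}\big(x_1,\dots,x_i,m_j(x_{i+1},\dots,x_{i+j}),\dots,x_\ell\big)=\pm m'_\ell(x_1,\dots,x_\ell;\fc(b)),
\]
where $\|x\|$ is the degree in $\cA$. If $\fc(b)=0$, then $(\cA,\{m_\ell\}_{\ell\geq0})$ is a curved, gapped, filtered $A_\infty$-algebra. Modulo positive powers of $T$, $m_0$ vanishes and $m_1$ is the Morse differential.
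\end{thm}

\begin{proof}
By proposition \ref{ends}, the contributions of the broken trajectories of index one add up to zero. Clusters have no automorphisms. So these broken trajectories correspond bijectively to the triples formed by a trajectory $C'$ of index zero, a leaf of $C'$, and a trajectory $C''$ of index zero ending at that leaf.

By lemma \ref{signs} and the associativity of linear gluing, such a triple contributes the composite of $m_{C'}$ and $m_{C''}$. The sign is that of moving $\xi''$ past the earlier inputs. When $C'$ is open and $C''$ is closed, we also use the last relation in $\cR$. The open breakings give the left side of the second identity, and the closed breakings give its right side. Closed $C'$ give the first identity.

The exponents lie in a discrete monoid by \eqref{energy}, which is the meaning of gapped. Finally, a trajectory of zero area with at most one leaf is a line.
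\end{proof}

\begin{rem}
The maps $m_C$ are composed of parallel transports and products in $\cR$, so they descend to its quotient rings. For every $L$ there is the homomorphism $(u,o)\mapsto\tau^{\mu(u)}$ to $\F_2[\tau^{\pm1}]$. A relative spin structure lifts it to $\Z[\tau^{\pm1}]$ (\cite[chapter 8]{FOOO}). A $Pin_\pm$ structure lifts it to a local system with that fiber, on which the monodromy may change the sign of $\tau$ (compare \cite{KS}). Without such a structure, a loop of disks may reverse $\fo_u$, and then $\cR$ has characteristic two.
\end{rem}

\begin{rem}
The terms added in proposition \ref{regular} can be taken arbitrarily small. Suppose that finitely many unperturbed spaces of index zero, broken trajectories included, consist of regular unbroken trajectories. We can then keep their counts unchanged.

For monotone $L$ with $N_L\geq2$ and generic data, lemma \ref{thin} thus allows $b=0$, and $m_1$ is the pearl differential. Indeed, deleting a side branch would leave a pearl trajectory of index at most $-2$, which is excluded by \cite{BC}. If $N_L\geq3$, then $m_0=0$ for degree reasons.
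\end{rem}

\begin{exe}\label{rp2}
The lagrangian $\R P^2\subset\C P^2$ is monotone and $Pin_-$, with $N_L=3$. Take a Morse function with critical points $x_0,x_1,x_2$ of indices $0,1,2$. Suppose that its mod $2$ pearl algebra had a lift with the constant coefficients $\Z[\tau^{\pm3}]$, deforming the integral Morse complex.

Then $m_1x_1=\pm2x_2$, and hence $m_1x_2=0$. For degree reasons $m_2(x_2,x_2)=k\tau^3x_1$. This element must be closed, so $k=0$. But $k$ is odd, because $x_2$ is invertible in the mod $2$ quantum cohomology of $\R P^2$ (\cite{BC}). So there is no such lift.
\end{exe}

\chapter{Families of clusters and morphisms}

\section{Restriction to faces}

Consider a regular datum over $P$, and a union $Q$ of closed faces. A trajectory whose output lies over $Q$ lies over $Q$, and so do its inputs. Projection to the zeros over $Q$ therefore commutes with all the operations. If $Q$ is contractible, the kernel of this projection is acyclic for the Morse differential $d$.

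\begin{lem}\label{extend}
Let $Q$ be contractible, and let $b$ be given over $Q$, with $\fc(b)$ having no exponent below $E\leq\infty$. Then $b$ extends over $P$ with the same property. The new exponents are sums of areas of trajectories and of exponents of $b$.
\end{lem}

\begin{proof}
Extend $b$ by zero. Suppose that the lowest term $oT^{E'}$ of $\fc(b)$ has $E'<E$. Then $E'>0$, and $o$ vanishes over $Q$. The lowest term of the identity $\fc'(\fc(b))=0$ reads $do=0$. So $o=dc$, with $c$ vanishing over $Q$. Replacing $b$ by $b-cT^{E'}$ removes this term and changes only higher ones. The exponents stay in a discrete monoid, so the process converges.
\end{proof}

\begin{lem}\label{cone}
Suppose that $\fc(b)=0$ has a solution for one regular closed datum $\cD_0$ over a point. Then one can choose solutions $b_\cD$, for all regular closed data $\cD$ over simplices of dimension at most two, compatibly with restriction to faces.
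\end{lem}

\begin{proof}
We use induction on the dimension of $\cD$. By proposition \ref{regular}, choose a regular closed datum on the cone over its simplex. We require it to be $\cD_0$ at the apex, $\cD$ on the base, and the cones already chosen over the facets of the base. A solution is already given on the union of the proper faces that contain the apex. This union is contractible. Extend the solution by lemma \ref{extend}, and restrict it to the base.
\end{proof}

\section{Categorical formulation}

A filtered $A_\infty$-morphism is a \emph{weak equivalence} if it is a quasi-isomorphism modulo positive powers of $T$. The category $hA_\infty(\Lambda)$ is obtained by inverting the weak equivalences.

Every regular datum has an underlying regular closed datum, and we use the solution given for it by lemma \ref{cone}. We write $\cA(L,\cD)$ for the resulting algebra. Morphisms come from the algebra of a family over an interval, as with the models of $[0,1]\times C$ in \cite{FOOO}.

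\begin{thm}\label{functor}
Suppose that $\fc(b)=0$ has a solution over $R$, for one regular closed datum over a point. Then $(L,\cD)\mapsto\cA(L,\cD)$ is a contravariant functor $h\mathcal L(M,\omega)\to hA_\infty(\Lambda)$.
\end{thm}

\begin{proof}
Given an isotopy between two objects, extend their data to a regular datum over the interval, by proposition \ref{regular}. The restrictions $r_0$ and $r_1$ to the ends are strict morphisms and weak equivalences. Put $H=r_0r_1^{-1}$.

Suppose that three such isotopies bound a triangle of lagrangians. Extend their data over the triangle. Each $H_{ij}$ then equals $r_ir_j^{-1}$, where $r_i$ is now the restriction from the triangle to its vertex $i$. Hence $H_{02}=H_{01}H_{12}$.

Apply this to three copies of one datum over a constant isotopy. We get $H=H^2$, so $H$ is the identity. A triangle with one constant side now shows that $H$ depends only on the homotopy class of the isotopy, and not on the extension. A general triangle gives the composition law.
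\end{proof}

The theorem of the introduction follows from theorems \ref{relations} and \ref{functor} and propositions \ref{torsion} and \ref{semipos}.

\begin{cor}
Under the same hypothesis, the $T$-adically completed bar complex of $\cA(L,\cD)$ defines a contravariant functor from $h\mathcal L(M,\omega)$ to the homotopy category of cochain complexes over $\Lambda$.
\end{cor}

\begin{proof}
It suffices to show that restriction to a vertex induces a homotopy equivalence. It is a split surjection of modules. For the Morse differential, its kernel is obtained by change of coefficients from an acyclic finite free complex over the fundamental groupoid of $L$, so it is contractible. The kernel on bar complexes is then contractible for the Morse differential. The rest of the bar differential lowers the length or raises the exponent by a definite amount, so the perturbation lemma applies.
\end{proof}

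\chapter{Regularity for spaces of trajectories}\label{c4}

\section{Classical results}

We use two standard theorems. Both concern inhomogeneous terms that are prescribed independently of the map.

\textbf{Compactness} (\cite{Gr}, \cite{MS}, \cite{Liu}). Consider solutions of bounded energy on marked disks or spheres, with $t$ convergent. Suppose that the inhomogeneous terms vanish, or else that the domains converge to a stable curve and the terms converge smoothly, with supports bounded away from the nodes and the boundary. Then a subsequence converges, without loss of energy, to a stable solution whose additional components are holomorphic. Flow lines of $X$, perturbed within bounded distance of their finite ends, subconverge to broken flow lines.

\textbf{Gluing} (\cite[chapter 10]{MS}, \cite[appendix B]{P}, \cite[section 4]{BC}, \cite{FOOOG}; for breakings, \cite{Hu}, \cite{We}). Consider a smooth finite dimensional family of domains and equations, with inhomogeneous terms supported away from the special points. Let $\cT_0$ be a small neighborhood, in its stratum, of a regular solution with one node or one breaking. Smooth the node with parameter $\rho$, or replace the breaking by a segment of transit time $1/\rho$. The nearby solutions, together with $\cT_0$, form a space homeomorphic to $\cT_0\times[0,\epsilon)$, with $\rho$ as second coordinate. Each slice is regular, and the orientation lines of the slices correspond under linear gluing.

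At a breaking, the upper piece may lie over a smaller face than the lower one. It remains regular over the larger face. Indeed, the normal component of a variation is determined by its value at the root, where it must vanish, and the leaves impose no condition on it.

\section{Compactness}

\begin{prp}\label{compact}
Every sequence of trajectories of bounded size subconverges to a possibly broken trajectory. The same holds if finitely many terms of $\nu$ are multiplied by convergent coefficients, within the bound of definition \ref{system}.
\end{prp}

\begin{proof}
The number of vertices and the energy are bounded, and only finitely many terms act. By lemma \ref{sites}, we may assume that the trees and the lists of subclusters and sites are constant. We may also assume that the lengths, the $t_v$, the heights and all the weights converge.

Fix a vertex. Call two frame sites $\phi_i$ and $\phi_i'$ on it \emph{commensurable} if $\phi_i^{-1}\phi_i'$ converges in $G$. We may assume that it diverges otherwise. In the coordinate $\phi_i$, the special points stay at distance at least $\delta$ from $K$, by (ii).

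If $\phi_i'$ is not commensurable with $\phi_i$, then $\phi_i^{-1}\phi_i'(K')$ eventually stays at distance at least $\delta/2$ from $K$. If it did not, the ratio of the two scales would tend to $0$ or $\infty$ along a subsequence. One of the two sets would then lie inside one of the disks of (ii) for the other site. But each set carries mass greater than $1$, by (i).

In each commensurability class, choose one site and mark two points of its set $K$. Pass to a stable limit of the marked domains. By the last two paragraphs, each class determines a component of the limit, on which the supports of its sites avoid the nodes and the boundary. The classical compactness theorem now gives a limit map.

We check that its components are live or ghosts, by induction from the top. A component that carries no limit of sites is holomorphic, so it is constant or live. On a component that carries one, each special point has mass at least $1$ above it, by induction. By (ii), which passes to the limit, no special point lies in $K$. By (i), the component has energy greater than $\hbar$. Inequality \eqref{energy} holds for it too, so it is live. The added markings thus lie on live components, and forgetting them leaves the ghosts stable.

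The limit is therefore a possibly broken cluster. Its pieces solve \eqref{floer}, by the continuity of the terms.
\end{proof}

\section{Transversality}\label{trans}

Let $C$ be a trajectory with a vertex. Let $\cY$ be the space of smooth inhomogeneous terms along $C$ with compact support in the interiors of the edges and of the live vertices, away from the special points.

\begin{lem}\label{span}
The linearization of \eqref{floer}, with $\nu(C)$ frozen, is onto modulo $\cY$. Every element of $\cY$ is the value on $C$ of a finite sum of terms having the type of $C$. If $C$ lies over the interior of $P$, these terms can be taken to vanish over $\partial P$.
\end{lem}

\begin{proof}
On a live vertex, consider the operator on sections vanishing at $\infty$ and at the special points. It is Fredholm, and $\cY$ is dense in $L^p$. So the linear equation can be solved modulo $\cY$, with any prescribed values at those points. The same holds on an edge of positive length, with any values at its ends. On a ghost, it can be solved exactly, with any prescribed value at $\infty$. Solving from the root upwards proves the first statement.

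For the second, treat each vertex and edge separately. Take for $\Pi_0$ a pattern from lemma \ref{sites}(3), and take $\lambda_0$ larger than all the interior lengths. Let $Y$ extend the given section from the graph of the map. Proper subclusters have smaller size, so only $S=C$ contributes.
\end{proof}

We next reduce \eqref{floer} to a classical problem. By lemma \ref{sites}(2), the sites of a cluster $C'$ near $C$ are continuations of sites of $C$. Hence
\[
\nu(C')=\nu_{\theta(C')},
\]
where $\theta(C')$ lists the continued frames and their coefficients $c(S)w_\alpha$, and $\nu_\vartheta$ is a smooth finite dimensional family of classical terms.

The function $\theta$ is smooth along smooth families in the stratum of $C$. By the implicit function theorem, it suffices to check this for the moments of the views. The only singular integrand is the direction from a special point, and a translation of the variable near that point makes the singularity independent of the parameters. Thus the true linearization differs from the frozen one by an operator of finite rank with values in $\cY$. In particular, it too is onto modulo $\cY$.

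Enlarge the family $\nu_\vartheta$ by finitely many elements of $\cY$, so that the classical problem for pairs $(C',\vartheta)$ is regular. Set the new components of $\theta$ equal to zero. On each ghost, fix the coordinate by normalizing the special points. Let $\cT_0$ be the manifold of classical solutions near $C$, with the live vertices parametrized.

On each live vertex, choose a pattern with the identity frame as a site, and let $az+c$ be its continuation. The conditions $a=1$, and $c=0$ on $\C$ or $\operatorname{Re}c=0$ on $\mathbb H$, fix the coordinate. Write them as $g(C')=0$. The trajectories near $C$ in its stratum are then the zeros of the smooth map
\begin{equation}\label{model}
f(C',\vartheta)=\big(\vartheta-\theta(C'),\,g(C')\big)
\end{equation}
on the finite dimensional manifold $\cT_0$. They are regular exactly where $df$ is onto.

\begin{prp}\label{regular}
Every regular datum over $\partial P$ extends to a regular datum over $P$. In particular, regular data exist over a point, for any $(J,\hbar,X)$. A regular datum has no trajectory of negative dimension, and finitely many of dimension zero and bounded size.
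\end{prp}

\begin{proof}
Start from any extension. Lines are regular because $X$ is Morse--Smale. We proceed in stages $(k,d)$, for $k=1,2,\dots$. For each $k$, the integer $d$ increases to $0$ from a lower bound, which exists by \eqref{energy}. Stage $(k,d)$ makes regular the set $\cZ$ of trajectories over the interior of $P$ that have dimension $d$ and size in $(k-1,k]$.

A sequence in $\cZ$ cannot acquire a new node or a breaking. If it did, the dimensions of the pieces of the limit would add up to at most $d-1$. One piece would have negative dimension, and it could not be a line. If another piece has a vertex, this piece has size at most $k-1$. Otherwise its dimension is less than $d$. In both cases it is excluded by an earlier stage, or by the hypothesis over $\partial P$.

So $\cZ$ is compact, and is covered by finitely many models \eqref{model}. By lemma \ref{span}, finitely many terms $\nu_i$ span the cokernels along $\cZ$. They vanish over $\partial P$, and their types have size in $(k-1,k]$. Consider $\nu+\sum c_i\nu_i$.

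The new terms do not act on clusters of size at most $k-1$. By proposition \ref{compact}, for small $c$ they create no trajectory belonging to an earlier stage, and the trajectories of the present stage stay near $\cZ$. By Sard's theorem in the finitely many models, these are regular for almost every small $c$.

Choose $c$ so small at each stage that the strict bound of definition \ref{system} survives in the limit. Each size is affected by finitely many stages. The last statement follows from the compactness of $\cZ$.
\end{proof}

\section{Trajectories of index one}

For a broken trajectory of index one, linear gluing defines a map $m_{C,\mathbf n}$, as in lemma \ref{signs}.

\begin{prp}\label{ends}
For a regular datum, every broken trajectory of index one has two pieces, both of index zero and without nodes. The sum of $m_{C,\mathbf n}(x_1,\dots,x_\ell;b,\dots,b)$ over the broken trajectories of index one and of a given type is zero.
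\end{prp}

\begin{proof}
Let $\cZ$ be the compact space of possibly broken trajectories of index one and of that type. By proposition \ref{regular}, only finitely many have a node or a breaking, and each of these has exactly one.

Near such a point, apply the classical gluing theorem to the manifold $\cT_0$ of \eqref{model}. We obtain a box $\cT_0\times I$. At a node, $I=[-\epsilon,\epsilon]$ has the coordinate $\lambda$, and the half $\lambda\geq0$ comes from the implicit function theorem. At a breaking, $I=[0,\epsilon]$.

By lemma \ref{sites}(2), $f$ extends continuously to the box. The normalizations determine both coordinates $z$ and $z'$ on a smoothed vertex, hence $z_0$ and $\rho$. So the zeros of $f$ correspond bijectively to the nearby points of $\cZ$. On the central slice, $f$ has a nondegenerate zero. Choose a small ball $B\subset\cT_0$ around it, and shrink $\epsilon$ so that $f\neq0$ on $\partial B\times I$. Then $f$ has the same degree $\pm1$ on every slice of $B\times I$.

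Outside the interiors of the boxes $B\times\frac12I$, the set $\cZ$ is compact and has no nodes or breakings. As in proposition \ref{regular}, add small generic terms that make it regular there. These terms serve only for this proof. Cut each box at levels of absolute value in $(\epsilon/2,\epsilon)$ that are transverse to the new space of solutions. What lies outside the cuts is a compact $1$-manifold. Since $m_{C,o}$ is locally constant, its boundary points, oriented outwards, contribute zero in total.

The signed number of points on a cut is the local degree of the equation on that slice. A small perturbation does not change this degree, and the reduction $f$ computes it. Each cut therefore contributes exactly as its central point does. By lemma \ref{signs}(1), the two cuts at a node cancel. The cut at a breaking contributes $m_{C,\mathbf n}$.
\end{proof}

\chapter{Closed clusters}\label{c5}

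It remains to solve $\fc(b)=0$. All data in this chapter are closed.

\section{Rotations of prime order}

A rotation $g$ of $\C$ acts on closed clusters by turning all their vertices at once. It normalizes $G$, so it also acts on frames, views, patterns and terms.

\begin{lem}\label{equiv}
Fix $(J,\hbar,X)$ over a point, and an integer $k$. For every sufficiently large prime $q$, there is a regular datum for which the trajectories of size in $(0,k]$ contribute zero to $\fc(b)$ over $\F_q$, for all $b$.
\end{lem}

\begin{proof}
Take $q$ greater than the number of edges of any cluster of size at most $k$. By \eqref{energy}, the live vertices of trajectories of that size represent finitely many nonzero classes modulo torsion, independently of $\nu$. Take $q$ dividing none of them. Let $g\neq1$ be a rotation with $g^q=1$, and let $C$ be a trajectory of size in $(0,k]$.

We claim that some pattern $\Pi_g$ has a single site in $C$, of weight one, and no site in $gC$.

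Suppose first that $C$ has live vertices. If the claim fails, lemma \ref{sites}(3) shows that $g^{-1}$ preserves the set of views from frames on them. By lemma \ref{views}, the $G$-orbits of these views correspond to the live vertices. There are fewer than $q$ of them, so $g$ fixes each orbit.

A view from a live vertex $v$ is then invariant under an affine map $\psi$ with the rotation angle of $g$. This map preserves the energy measure of $u_v$, so it is a rotation of order $q$. The view records the graph of $u_v$, so $u_v\circ\psi=u_v$ on the support of the energy. Both maps are locally constant elsewhere, so they agree everywhere. The class of $u_v$ is then divisible by $q$, a contradiction.

If $C$ has only ghosts, apply the same argument to the lower flags of the edges of positive length. If the claim failed, $g$ would fix the view from a leaf. But over $S^1$ this view is nonzero and has fewer than $q$ atoms. This proves the claim. In particular, $\Z/q$ acts freely.

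Now run the proof of proposition \ref{regular}, starting from $\nu=0$. Up to size $k$, modify each term supplied by lemma \ref{span} at $C$ as follows. Add the patterns $\Pi_g$ to its shape, so that it keeps its value on $C$ and vanishes on every $gC$. Then sum its $q$ rotations. The sum is invariant and has the same value on $C$, so invariant perturbations span the cokernels.

We obtain a regular datum whose trajectories of size in $(0,k]$ fall into free orbits. Turning a trajectory together with its perturbation is a continuous deformation through regular solutions. Hence $m_{gC}=m_C$, and each orbit contributes a multiple of $q$.
\end{proof}

\begin{prp}\label{torsion}
For every regular closed datum over a point, $\fc(b)=0$ has a solution over $R=\Z[1/N]$.
\end{prp}

\begin{proof}
Start from $b=0$, and argue as in lemma \ref{extend}. It suffices to show that the lowest term $oT^E$ of $\fc(b)$ is always exact. We have $do=0$. Since $o$ has degree one in $\cB$, its class lies in $H^{odd}(M;R)\otimes\Z[H_2(M)]$. By the choice of $N$, this is a free $R$-module.

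All the exponents of $b$ are sums of positive areas, so they exceed $\hbar/2$. For any such $b$, only trajectories of size at most $k=\lceil14E/\hbar\rceil$ contribute up to the exponent $E$. Let $q$ be a large prime not dividing $N$. Join the given datum to that of lemma \ref{equiv} by a regular datum over $[0,1]$, keeping $\hbar$ constant.

By lemma \ref{extend}, $b$ extends over $\F_q$ to $\tilde b$ with $\fc(\tilde b)=\tilde oT^E+\cdots$. The exponents of $\tilde b$ again exceed $\hbar/2$. The cocycle $\tilde o$ restricts to $o$ at one end. At the other end $\fc$ agrees with $d$ up to the exponent $E$, so $\tilde o$ restricts to a coboundary.

Both restrictions are quasi-isomorphisms, so $o$ is exact modulo $q$. Its class is thus divisible by all large primes in a free $R$-module, and it vanishes.
\end{proof}

\section{The semipositive case}

Recall that $M$ is semipositive if no $\beta\in\pi_2(M)$ has $\omega(\beta)>0$ and $3-n\leq c_1(\beta)<0$.

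\begin{lem}\label{thin}
Let $M$ be semipositive. For generic $(J,X)$ over a point and $\nu=0$, every possibly broken closed trajectory without leaves has index at least one.
\end{lem}

\begin{proof}
For generic $J$, every holomorphic sphere has $c_1\geq0$, and the simple pointed spheres of Chern number $c'$ form a manifold of dimension $2n-4+2c'$ (\cite{HS}, \cite{MS}). Choose the unstable manifolds transverse to their evaluation maps.

Let the trajectory have Chern number $c$ and output $y_0$. The path from the root to a lowest live vertex is a possibly broken flow line of $X$. So a simple sphere of Chern number at most $c$ meets an unstable manifold of dimension at most $|y_0|$. Hence $|y_0|\geq4-2c$, and the index $|y_0|+2c-3$ is at least one.
\end{proof}

The unperturbed datum need not be regular, so we join it to one that is.

\begin{prp}\label{semipos}
If $M$ is semipositive, then $\fc(b)=0$ has a solution over $\Z$, for every regular closed datum over a point.
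\end{prp}

\begin{proof}
Consider data over $[0,1]$ equal to the given datum at $0$ and to that of lemma \ref{thin} at $1$. Call the zeros over $1$ \emph{idle}, and likewise the leaves converging to them. For idle $y$, let $j(y)\in[1,\infty]$ be the least index of a possibly broken trajectory without leaves and with output $y$. For a trajectory whose output is not idle, put
\[
\ind^+C=\ind C+\sum_{\text{idle leaves}}(j(y_i)+1).
\]
Call $C$ \emph{relevant} if $\ind^+C\leq1$. A relevant trajectory with an idle leaf has negative dimension.

Consider a limit of relevant trajectories. Its pieces over $1$ form upper subtrees. Cap the leaves of such a subtree by trajectories of least index. If the output of the subtree is $y$, the result has index at least $j(y)$. The remaining pieces $C^{(i)}$ therefore satisfy
\[
\sum_i(\ind^+C^{(i)}+1)\leq2 .
\]
Suppose that no relevant piece has negative dimension. Then every $\ind^+C^{(i)}$ is nonnegative, so every $C^{(i)}$ is relevant. None of them can have an idle leaf, so the limit has no piece over $1$.

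The induction of proposition \ref{regular} therefore applies to the relevant trajectories alone. It makes those of dimension at most zero regular, without changing the data at the ends. For the same reason, proposition \ref{ends} holds for the trajectories with no idle output or leaf.

So $\fc$ is defined on the span of the zeros that are not idle, and satisfies $\fc'(\fc(b))=0$ there. This span is the Morse complex of the pair $([0,1]\times M,\{1\}\times M)$, which is acyclic. The argument of lemma \ref{extend} solves $\fc(b)=0$ in it, over $\Z$. Restriction to $0$ gives the required solution.
\end{proof}

\end{document}
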